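\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[all]{xy}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\sI}{\mathcal{I}}
\newcommand{\sR}{\mathcal{R}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Lot}{\otimes^{\mathbf{L}}}
\newcommand{\br}[1]{\langle #1\rangle}

\begin{document}

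\title[$K$-theory of commutative rings]{On the inverse problem for the algebraic $K$-theory of commutative rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every sequence $(G_n)_{n\in\Z}$ of abelian groups is the reduced algebraic $K$-theory of a commutative integral domain of any given positive characteristic. We also determine the sequences that occur as the Bass Nil groups of a commutative $\Q$-algebra: the only constraint is that each term be a $\Q$-vector space of dimension zero or infinity. It follows that there is no degree $n$ in which $K_n$-regularity can be tested with a fixed number of polynomial variables.
\end{abstract}

\maketitle

\section{Introduction}

Claborn \cite{Cl} proved in 1966 that every abelian group is the class group of a Dedekind domain, and hence the reduced $K_0$ of a commutative ring. The inverse problem for algebraic $K$-theory asks to what extent the $K$-groups can be prescribed in all degrees at once. Progress on it has come from non-commutative constructions. The suspension rings of \cite{KV}, \cite{Ge}, \cite{Wa} shift $K$-theory by one degree, and Berrick--Matthey \cite{BM} combined them with $C^*$-algebras to prescribe $K$-groups in low degrees. More recently, Ramzi--Sosnilo--Winges \cite{RSW} showed that every spectrum is the $K$-theory of a stable $\infty$-category.

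These methods use infinite matrices or categories in an essential way. Moreover, commutativity does impose restrictions: the $K$-groups of a non-zero commutative ring cannot vanish in all large degrees (Remark~\ref{rem:summand}). We therefore pose the commutative problem for the $K$-groups of an augmented ring relative to its base. Our first result, proven in \S\ref{sec:K}, solves it.

\begin{thm}\label{thm:K}
Let $p$ be a prime and let $(G_n)_{n\in\Z}$ be any sequence of abelian groups. Then there is a commutative augmented $\F_p$-algebra $R$, which is a $K$-regular integral domain, such that
\[
K_n(R)\simeq K_n(\F_p)\oplus G_n\quad\text{for all } n\in\Z .
\]
There is also a commutative augmented $\Z$-algebra $R'$ with $K_n(R')\simeq K_n(\Z)\oplus G_n$ for all $n\in\Z$.
\end{thm}

For instance, taking $p=2$, one can prescribe independently $\widetilde K_0$, $K_1$, all $K_{2i}$ with $i>0$, and all negative $K$-groups of a domain.

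There is a parallel problem for the Nil groups $NK_n(R)=K_n(R[t])/K_n(R)$. By Weibel \cite{We1}, they are modules over the big Witt vectors of $R$. When $\Q\subset R$, this structure, with its Frobenius and Verschiebung operators, gives
\begin{equation}\label{eq:typical}
NK_n(R)\simeq TK_n(R)\otimes_\Q t\Q[t]
\end{equation}
for a $\Q$-vector space $TK_n(R)$; see \cite[(0.3)]{CHWW1}. Whether Nil groups of different degrees constrain each other is an old question. In 1972, Bass \cite[(VI)$_n$]{Ba} asked if $K_n(R)=K_n(R[t])$ implies $K_n(R)=K_n(R[t_1,t_2])$. Corti\~nas, Haesemeyer, Walker and Weibel showed that for $\Q$-algebras this amounts to asking if $NK_n(R)=0$ implies $NK_{n-1}(R)=0$. They proved this for algebras essentially of finite type over a field of infinite transcendence degree over $\Q$ \cite{CHWW1}, and found a normal surface over $\Q$ for which it fails with $n=0$ \cite{CHWW2}. We show in \S\ref{sec:Nil} that, for the underlying groups, \eqref{eq:typical} is the only constraint.

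\begin{thm}\label{thm:Nil}
For a sequence $(V_n)_{n\in\Z}$ of abelian groups, the following are equivalent:
\begin{enumerate}
\item There is a commutative $\Q$-algebra $R$ with $NK_n(R)\simeq V_n$ for all $n\in\Z$.
\item Each $V_n$ is either zero or an infinite-dimensional $\Q$-vector space.
\end{enumerate}
When they hold, $R$ can be taken to be reduced.
\end{thm}

The question of Bass is the case $s=1$ of the following consequence.

\begin{cor}\label{cor:Bass}
For all $n\in\Z$ and $s\ge 1$, there is a reduced commutative $\Q$-algebra $R$ such that $K_n(R)\to K_n(R[t_1,\cdots,t_s])$ is an isomorphism, while $K_n(R)\to K_n(R[t_1,\cdots,t_{s+1}])$ is not.
\end{cor}

Our rings arise from infinite constructions. We make no claim about noetherian rings, or about Nil groups with torsion.

Both theorems rest on Theorem~\ref{thm:loop}. It realizes homotopy fibers, and integral linear combinations of homomorphisms, by commutative algebras and actual homomorphisms between them. The model is the path and loop rings of Karoubi--Villamayor \cite{KV}, with loops concatenated by subdivision as in Corti\~nas--Thom \cite{CT}. Those constructions are suited to theories that are homotopy invariant and excisive, which $K$ and $NK$ are not. We replace the affine line by an interval that is infinitely flat at its ends, which restores excision. For $NK$, we also let the interval shrink to a point over the singular locus.

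\bigskip

\textbf{Conventions.} All rings and algebras are commutative. A \emph{ring} has a unit, and a \emph{$C$-ring} is a ring with a homomorphism from $C$. In \S\S\ref{sec:exc}--\ref{sec:Nil}, an \emph{algebra} need not have a unit, and homomorphisms of algebras need not preserve units. We work over a field $k$ and write $\otimes$ for $\otimes_k$. The letter $P$ always denotes a smooth $k$-ring. We write $K$ for the non-connective $K$-theory spectrum, and $NK(R)$ for the fiber of $K(R[t])\to K(R)$, $t\mapsto 0$. A ring $R$ is \emph{$K$-regular} if $K(R)\simeq K(R[t_1,\cdots,t_s])$ for all $s$. The cotangent complex is denoted by $\LL$, and $\Omega^i=0$ for $i<0$.

\section{Recollections on excision}\label{sec:exc}

\subsection{Tor-unital algebras}

\begin{defn}
An ideal $J$ of a ring $A$ is \emph{Tor-unital} if $J\Lot_A A/J=0$. Equivalently, $J\Lot_AJ\to J$ is a quasi-isomorphism, or $\Tor_i^A(A/J,A/J)=0$ for all $i>0$.
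\end{defn}

The next lemma lets us speak of Tor-unital algebras. It is known (see \cite{Q3}, \cite{Mo}), and we recall the argument.

\begin{lem}\label{lem:intrinsic}
Tor-unitality depends only on $J$, and not on the ambient ring $A$.
\end{lem}

\begin{proof}
Call a $J$-module $F$ \emph{special} if it is the colimit of a sequence $J^{(X_0)}\to J^{(X_1)}\to\cdots$ given by column-finite matrices with entries in $J$. For any ambient ring $A$, such an $F$ is also the colimit of the modules $A^{(X_i)}$. So it is a flat $A$-module with $F=JF$.

Every $A$-module $M$ with $M=JM$ is a quotient of a special module: take $X_i=M$ and write each element of $M$ as a $J$-linear combination of elements of $M$. If $M\Lot_AA/J=0$, the kernel has the same property. Thus, if $J$ is Tor-unital in $A$, it has a resolution by special modules.

Let $A'$ be another ambient ring. A $J$-linear map of $A'$-modules with source $F=JF$ is $A'$-linear. So the above resolution is a flat resolution over $A'$, and it vanishes on tensoring with $A'/J$.
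\end{proof}

\begin{lem}\label{lem:TU}
\begin{enumerate}
\item The class of Tor-unital $k$-algebras contains all $k$-rings. It is closed under extensions, filtered colimits, direct sums and tensor products.
\item If $J$ is a Tor-unital algebra over a ring $C$ and $C'$ is a flat $C$-ring, then $J\otimes_CC'$ is Tor-unital.
\item If $A\to B$ is a surjection of rings with $\LL_{B/A}=0$, then its kernel is Tor-unital. This applies when $A$ and $B$ are perfect $\F_p$-rings.
\end{enumerate}
\end{lem}

\begin{proof}
If $J'\subset J$ are ideals of $A$ and $J'$ is Tor-unital, then $A/J\Lot_AA/J\simeq A/J\Lot_{A/J'}A/J$. This gives closure under extensions. The rest of (1) and (2) follows from Lemma~\ref{lem:intrinsic}, the K\"unneth formula, and the compatibility of $\Tor$ with filtered colimits and flat base change. Part (3) follows from Quillen's spectral sequence
\[
H_{i+j}(\operatorname{Sym}^j_B\LL_{B/A})\Rightarrow\Tor^A_{i+j}(B,B)
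\]
of \cite[Theorem~6.3]{Q1}. For a perfect ring $A$, the Frobenius acts on $\LL_{A/\F_p}$ both invertibly and by zero, so $\LL_{A/\F_p}=0$.
\end{proof}

\subsection{Excision}

For a $k$-algebra $J$, let $J^+=k\oplus J$. For $E=K$ or $NK$, let $E(J)$ be the fiber of $E(J^+)\to E(k)$, and write $E_n=\pi_nE$. This agrees with the usual $E(J)$ when $J$ has a unit, and it commutes with filtered colimits.

\begin{thm}[{Suslin \cite{Su}; see also \cite{Ta}}]\label{thm:exc}
Let $A\to A'$ be a ring homomorphism that maps a Tor-unital ideal $J$ isomorphically onto an ideal of $A'$. Then the map of relative spectra $K(A,J)\to K(A',J)$ is an equivalence.
\end{thm}

Applying this to $J$ and to $J[t]$, we see that an extension $0\to J\to J'\to J''\to 0$ of Tor-unital $k$-algebras gives a natural fiber sequence $E(J)\to E(J')\to E(J'')$. In particular, $E$ commutes with direct sums of Tor-unital algebras. We refer to these facts as \emph{excision}.

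\section{Loop algebras}\label{sec:loop}

In this section, $E$ is either $K$ or $NK$. We fix a $k$-ring $C$ and a Tor-unital ideal $\fc\subset C$. The case $\fc=C$ is allowed. Our goal is Theorem~\ref{thm:loop}.

\subsection{An interval}

\begin{lem}\label{lem:interval}
There is a $C$-ring $\sI$, with an involution $\rho$ and $C$-ring homomorphisms $\ev_0$ and $\ev_1=\ev_0\circ\rho$ from $\sI$ to $C$, such that the following hold:
\begin{enumerate}
\item $\sI$ is a sequential colimit of polynomial rings over $C$, and $\sI/\fc\sI=C/\fc$.
\item The ideals $\fp_i=\ker(\ev_i)$ are Tor-unital, and $\fc\subset\fp_0+\fp_1$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $Q=C[x_a\mid a\in\fc]$, with $\ev_0(x_a)=0$ and $\rho(x_a)=a-x_a$. For $c,d,e\in\fc$, put
\[
\mu(c,d,e)=e\,x_cx_d+d\,x_cx_e+c\,x_dx_e-2x_cx_dx_e .
\]
Expanding, one finds $\rho(\mu(c,d,e))=cde-\mu(c,d,e)$. Since $\fc=\fc^4$, we can fix for each $a\in\fc$ an expression $a=\sum_\nu b_\nu c_\nu d_\nu e_\nu$ with all factors in $\fc$. Define a $C$-ring endomorphism $\phi$ of $Q$ by
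\[
\phi(x_a)=\sum\nolimits_\nu b_\nu\,\mu(c_\nu,d_\nu,e_\nu).
\]
Then $\rho\phi=\phi\rho$ and $\ev_0\phi=\ev_0$. So $\rho$ and $\ev_0$ pass to the colimit $\sI$ of $Q\xrightarrow{\phi}Q\xrightarrow{\phi}\cdots$.

Let $\fa\subset Q$ be the ideal generated by the variables. We have $\phi(\fa)\subset\fc\fa^2$, which gives (1). The algebra $\Tor^Q_*(C,C)$ formed with $\ev_0$ is the exterior algebra on $\fa/\fa^2$, so $\phi$ kills its part of positive degree. Hence $\fp_0$ is Tor-unital, and so is $\fp_1=\rho(\fp_0)$. Finally, $a=x_a+\rho(x_a)\in\fp_0+\fp_1$.
\end{proof}

\subsection{Admissible algebras}

For a $C$-algebra $J$, put $J\br r=J\otimes_C\sI^{\otimes_Cr}$. This is an exact functor of $J$. We regard $\gamma\in J\br1$ as a path with ends $\gamma(i)=\ev_i(\gamma)\in J$, and elements of $J$ as constant paths.

\begin{defn}\label{defn:adm}
A $C$-algebra $J$ is \emph{admissible} (for $E$) if
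\begin{enumerate}
\item $J$ is reduced and Tor-unital;
\item $J\Lot_CC/\fc=0$;
\item $E(J\otimes P)\to E(J\br r\otimes P)$ is an equivalence for all $r\ge0$ and all $P$.
\end{enumerate}
\end{defn}

If $J$ is admissible, so are $J\otimes P$ and $J\br1$. By Lemma~\ref{lem:TU} and excision, admissible algebras are closed under extensions, direct sums and filtered colimits. All homomorphisms between them are understood to be $C$-linear.

\begin{thm}\label{thm:loop}
\begin{enumerate}
\item For a homomorphism $f:J\to J'$ of admissible algebras, there is an admissible algebra $F(f)$, functorial in $f$, such that $E(F(f))$ is naturally the fiber of $E(J)\to E(J')$.
\item For an admissible algebra $J$ and a non-empty totally ordered set $Y$, there is an admissible algebra $\Lambda_YJ$, functorial in $J$, with natural isomorphisms $E_n(\Lambda_YJ)\simeq E_{n+1}(J)$.
\item Let $(f_x:J_x\to J')_{x\in X}$ be a non-empty family of homomorphisms of admissible algebras, and let $\epsilon_x=\pm1$. For every $Y$, there are $Y'$ and an algebra homomorphism
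\[
\bigoplus\nolimits_{x\in X}\Lambda_YJ_x\to\Lambda_{Y'}J'
\]
which induces $\sum_x\epsilon_xf_{x*}$ under the isomorphisms of $(2)$.
\end{enumerate}
These constructions commute with $-\otimes P$, and they do not depend on $E$.
\end{thm}

The main point is that the algebra of loops is again Tor-unital. Put
\[
\Gamma J=\{\gamma\in J\br1\mid\gamma(0)=0\},\qquad \Lambda J=\{\gamma\in\Gamma J\mid\gamma(1)=0\}.
\]

\begin{lem}\label{lem:loop}
Let $J$ be admissible. Then $\Lambda J$ and $\Gamma J$ are admissible, $E(\Gamma J)=0$, and the sequence
\begin{equation}\label{eq:loop}
0\to\Lambda J\to J\br1\xrightarrow{(\ev_0,\ev_1)}J\oplus J\to0
\end{equation}
is exact. Its boundary map $\partial$ satisfies $\partial(\alpha,0)=-\partial(0,\alpha)$, and $\alpha\mapsto\partial(0,\alpha)$ is an isomorphism $E_{n+1}(J)\to E_n(\Lambda J)$. The involution $\rho$ acts on $E_n(\Lambda J)$ by $-1$.
\end{lem}

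\begin{proof}
Let $C_i=\sI/\fp_i$. The homology of $C_0\Lot_\sI C_1$ is killed by $\fp_0+\fp_1$, hence by $\fc$. So Definition~\ref{defn:adm}(2) gives $J\Lot_CC_0\Lot_\sI C_1=0$, and therefore $J\Lot_C\fp_0\Lot_\sI C_1\simeq J$. Since $\fp_0$ is a $C$-linear summand of $\sI$, we have $J\Lot_C\fp_0=\Gamma J$. Tensoring this over $\sI$ with $\fp_1\to\sI\to C_1$, we get a distinguished triangle
\[
J\br1\Lot_\sI\fp_0\Lot_\sI\fp_1\to\Gamma J\xrightarrow{\ev_1}J .
\]
The first term has no homology in negative degrees. Hence $\ev_1:\Gamma J\to J$ is surjective and the first term is $\Lambda J$. Adding constant paths, we see that \eqref{eq:loop} is exact.

The algebra $\Lambda J$ is an ideal of the ring $T=(C\oplus J)\otimes_C\sI$. By the above, its inclusion into $T$ is the derived tensor product over $T$ of the three maps
\[
J\br1\to T,\qquad T\Lot_\sI\fp_0\to T,\qquad T\Lot_\sI\fp_1\to T.
\]
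As $J\br1$, $\fp_0$ and $\fp_1$ are Tor-unital, each of these maps $N\to T$ induces a quasi-isomorphism $N\Lot_TN\to N$. This property passes to tensor products, so $\Lambda J$ is Tor-unital. It is reduced because $J\br1$ is.

Conditions (2) and (3) of Definition~\ref{defn:adm} for $\Lambda J$ now follow from \eqref{eq:loop} and excision. The algebra $\Gamma J$ is an extension of $J$ by $\Lambda J$, so it is admissible too.

Both $\ev_i$ are left inverse to $J\to J\br1$, which induces an equivalence on $E$. Thus $E(\Gamma J)=0$, and the map $E_n(J\br1)\to E_n(J)^2$ is identified with the diagonal. This proves the assertions on $\partial$. The last assertion holds because $\rho$ exchanges the two ends.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:loop}]
(1) Put $F(f)=\{(a,\gamma)\in J\oplus\Gamma J'\mid\gamma(1)=f(a)\}$. The surjections $F(f)\to J$ and $\Gamma J'\to J'$ have the same kernel $\Lambda J'$. So $F(f)$ is admissible, and $E(F(f))$ is the homotopy pull-back of $E(J)\to E(J')\leftarrow E(\Gamma J')=0$.

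(2) First let $Y=\{1<\cdots<m\}$. Let $\Lambda_YJ\subset J\br1^m$ consist of the tuples $(\gamma_1,\cdots,\gamma_m)$ with
\[
\gamma_1(0)=0,\qquad\gamma_i(1)=\gamma_{i+1}(0)\ \ (1\le i<m),\qquad\gamma_m(1)=0 .
\]
Evaluation at the junctions gives an extension
\[
0\to(\Lambda J)^m\to\Lambda_YJ\to J^{m-1}\to0,
\]
so $\Lambda_YJ$ is admissible. This extension maps to the sum of $m$ copies of \eqref{eq:loop}. Hence its boundary map sends a class $\alpha$ at the $i$-th junction to the element with $\partial(0,\alpha)$ in position $i$, with $-\partial(0,\alpha)$ in position $i+1$, and with zeros elsewhere. This map is injective, and its image is the kernel of the sum $E_n(\Lambda J)^m\to E_n(\Lambda J)$. Therefore the $m$ inclusions $\iota_y:\Lambda J\to\Lambda_YJ$ all induce one and the same isomorphism on $E_n$.

For finite ordered sets $Y\subset Y'$, define $\Lambda_YJ\to\Lambda_{Y'}J$ by inserting at each new position the constant path forced by the matching conditions. These homomorphisms are compatible with compositions and with the $\iota_y$. For arbitrary $Y$, let $\Lambda_YJ$ be the colimit over the non-empty finite subsets of $Y$. It is admissible, and the $\iota_y$ still induce a single isomorphism. Composing with Lemma~\ref{lem:loop}, we obtain (2).

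(3) Under the isomorphisms of (2), the map $\Lambda_YJ\to\Lambda_{Y'}J$ attached to $Y\subset Y'$ induces the identity. Applying $\rho$ to each component gives a homomorphism $\Lambda_YJ\to\Lambda_{Y^{\rm op}}J$, which induces $-1$ by Lemma~\ref{lem:loop}.

Choose a total order on $X$. Let $Y_x$ be a copy of $Y$ if $\epsilon_x=1$, and a copy of $Y^{\rm op}$ if $\epsilon_x=-1$. Let $Y'$ be the ordered disjoint union of the $Y_x$. We get homomorphisms
\[
h_x:\Lambda_YJ_x\to\Lambda_{Y_x}J'\to\Lambda_{Y'}J'
\]
that induce $\epsilon_xf_{x*}$. An element in the image of $h_x$ has zero components outside $Y_x$. So the images of different $h_x$ annihilate each other, and $\sum_xh_x$ is an algebra homomorphism.

The last sentence of the theorem is clear from the definitions.
\end{proof}

\section{Prescribing the $K$-groups}\label{sec:K}

We prove Theorem~\ref{thm:K} in this section. Let $k=\overline{\F}_p$ and take $C=\fc=k$ in \S\ref{sec:loop}.

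Let $\sR$ be the class of reduced Tor-unital $k$-algebras $J$ such that $NK(J\otimes P)=0$ for all $P$. It contains the filtered colimits of smooth $k$-rings, and it is closed under direct sums, extensions and $-\otimes P$. By Lemma~\ref{lem:interval}(1), its members are admissible for both $K$ and $NK$. So Theorem~\ref{thm:loop} with $E=NK$ shows that $\sR$ is closed under the operations $F$ and $\Lambda_Y$.

\subsection{Killing the Bott element}

By \cite{Q2}, we have $K_0(k)=\Z$, the groups $K_{2i-1}(k)$ for $i>0$ are torsion groups without $p$-torsion, and all other $K$-groups of $k$ vanish. For a prime $\ell\ne p$, the homotopy ring of the $\ell$-completion $K(k)^\wedge_\ell$ is $\Z_\ell[\beta]$, where $\beta$ is any generator of $\pi_2=T_\ell(k^\times)$; see \cite[VI.1.4]{We2}.

\begin{prop}\label{prop:Z}
For every $n\in\Z$, there is an algebra $Z_n\in\sR$ with $K_n(Z_n)\simeq\Z$ and $K_i(Z_n)=0$ for $i\ne n$.
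\end{prop}

\begin{proof}
\textbf{Step 1.} We construct $Z_{-2}$. Choose a surjection $\chi:\Z_{(p)}\to k^\times$ with kernel $\Z$. With $\varepsilon$ the augmentation of a group ring, consider the commutative square
\[
\xymatrix{k[\Z]\ar[r]\ar[d]_{\varepsilon}&k[\Z_{(p)}]\ar[d]^{(\varepsilon,\chi)}\\ k\ar[r]&k\times k}
\]
in $\sR$. Apply $F$ to the rows, and then to the induced map between the results. We get an algebra $Z_{-2}\in\sR$ whose $K$-theory is the total fiber of the square of $K$-theory spectra.

Let $M$ be the cofiber of $K(k[\Z])\to K(k[\Z_{(p)}])$. The cofiber for the bottom row is $K(k)$, so we have a map of $K(k)$-modules $g:M\to K(k)$. It suffices to prove that the cofiber $X$ of $g$ has $\pi_0X=\Z$ and no other homotopy.

Write $\widetilde K(-)$ for the cofiber of $K(k)\to K(-)$. The fundamental theorem gives $\widetilde K(k[\Z])\simeq\Sigma K(k)$ as a $K(k)$-module. Passing to the colimit over the subgroups $\frac1m\Z\subset\Z_{(p)}$, it also gives $\pi_i\widetilde K(k[\Z_{(p)}])=K_{i-1}(k)\otimes_\Z\Z_{(p)}$. This is $\Z_{(p)}$ for $i=1$, and zero otherwise. From the cofiber sequence
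\[
\Sigma K(k)\to\widetilde K(k[\Z_{(p)}])\to M,
\]
we find that $\pi_iM=0$ for $i\le0$ and $i=2$, that $\pi_1M=\Z_{(p)}/\Z$, and that $\pi_iM=K_{i-2}(k)$ for $i\ge3$. Thus $X$ is connective, $\pi_0X=\Z$, and the higher homotopy groups of $X$ are torsion groups without $p$-torsion.

Let $\ell\ne p$. The middle term of the above sequence has trivial $\ell$-completion, so $M^\wedge_\ell\simeq\Sigma^2K(k)^\wedge_\ell$ as a module over $K(k)^\wedge_\ell$. On $\pi_1$, the map $g$ is the isomorphism induced by $\chi$. Since $\pi_2M=K_2(k)=0$, the map $\pi_2(g^\wedge_\ell)$ is the induced isomorphism of Tate modules. So $g^\wedge_\ell$ is multiplication by a generator $\beta$, and $\pi_*X^\wedge_\ell=\Z_\ell[\beta]/(\beta)$. It follows that $\ell$ acts invertibly on $\pi_iX$ for $i>0$. As this holds for all $\ell\ne p$, these groups vanish.

\textbf{Step 2.} Let $J\in\sR$. Then $\Lambda J\in\sR$ and $K_i(\Lambda J)\simeq K_{i+1}(J)$. On the other hand, the fundamental theorem for $J^+$ and excision give $K_i(J[t,t^{-1}])\simeq K_i(J)\oplus K_{i-1}(J)$. So, if $f:J[t,t^{-1}]\to J$ is evaluation at $t=1$, then $F(f)\in\sR$ and $K_i(F(f))\simeq K_{i-1}(J)$. Iterating these two operations on $Z_{-2}$ gives all $Z_n$.
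\end{proof}

\begin{cor}\label{cor:all}
For every sequence $(G_n)_{n\in\Z}$ of abelian groups, there is an algebra $J\in\sR$ with $K_n(J)\simeq G_n$ for all $n$.
\end{cor}

\begin{proof}
Taking direct sums, we reduce to realizing one group $G$ in one degree $n$. Choose a resolution
\[
0\to\Z^{(U)}\xrightarrow{(m_{vu})}\Z^{(V)}\to G\to0
\]
with $U\ne\emptyset$. Put $Z=Z_{n+2}$ and
\[
X=\{(u,v,i)\in U\times V\times\Z\mid1\le i\le|m_{vu}|\}.
\]
For $x=(u,v,i)$, let $\epsilon_x$ be the sign of $m_{vu}$, and let $f_x:Z\to\bigoplus_VZ$ be the $v$-th inclusion. The projection $X\to U$ has finite fibers, so it gives a diagonal homomorphism $\bigoplus_U\Lambda Z\to\bigoplus_X\Lambda Z$. Compose this with the homomorphism of Theorem~\ref{thm:loop}(3), where $Y$ is a point. We obtain
\[
h:\bigoplus\nolimits_U\Lambda Z\to\Lambda_{Y'}\Bigl(\bigoplus\nolimits_VZ\Bigr).
\]
The $K$-groups of both sides are concentrated in degree $n+1$, where $h$ induces the matrix $(m_{vu})$. Hence $F(h)$ has the required $K$-groups.
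\end{proof}

\subsection{Passage to integral domains}

The algebras above have many zero-divisors. We remove them with the help of perfect rings.

\begin{prop}\label{prop:domain}
Let $J\in\sR$. Then there are a $k$-ring $S$ which is an integral domain, and a $k$-subalgebra $I\subset S$ with $1\notin I$, such that $I\in\sR$ and $K_n(I)\simeq K_{n+1}(J)$ for all $n$.
\end{prop}

\begin{proof}
Let $D=k[x^{1/p^\infty}]$. Let $\fd_0\subset D$ be the ideal of functions vanishing at $0$, and $\fd\subset\fd_0$ that of functions vanishing at $0$ and $1$. Both are Tor-unital by Lemma~\ref{lem:TU}(3). For any $J'\in\sR$, we have $J'\otimes D\in\sR$ and $K(J')\simeq K(J'\otimes D)$. So, by excision, $J'\otimes\fd_0$ and $J'\otimes\fd$ lie in $\sR$, and
\begin{equation}\label{eq:perf}
K(J'\otimes\fd_0)=0,\qquad K_n(J'\otimes\fd)\simeq K_{n+1}(J').
\end{equation}

Since $J$ is reduced, it embeds in a product $B_0$ of algebraically closed fields over $k$. We claim that $B_0\in\sR$. Each local ring of $B_0$ is a field, and it is a filtered colimit of direct factors of $B_0$. So an element of $NK_n(B_0\otimes P)$ vanishes over an open and closed neighborhood of each prime. By quasi-compactness, it vanishes over all members of a finite partition of $\operatorname{Spec}(B_0)$ into open subsets. Hence it is zero, as claimed.

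The ring $B=k\oplus(B_0\otimes\fd_0)\subset B_0[x^{1/p^\infty}]$ is perfect and contains $J\otimes\fd$. It lies in $\sR$, and $K(k)\simeq K(B)$ by \eqref{eq:perf}. Choose a surjection $S\to B$ of $k$-rings, where $S$ is the perfection of a polynomial ring over $k$. Then $S$ is a domain in $\sR$ with $K(k)\simeq K(S)$. The kernel $\fb$ of $S\to B$ is Tor-unital by Lemma~\ref{lem:TU}(3). By excision, $\fb\in\sR$ and $K(\fb)=0$.

Let $I$ be the inverse image of $J\otimes\fd$ in $S$. The extension $0\to\fb\to I\to J\otimes\fd\to0$ and \eqref{eq:perf} prove the proposition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:K}]
By Corollary~\ref{cor:all}, there is $J\in\sR$ with $K_{n+1}(J)\simeq G_n$ for all $n$. Take $I\subset S$ as in Proposition~\ref{prop:domain}, and put $R=\F_p\oplus I\subset S$ and $R'=\Z\oplus I$. By Theorem~\ref{thm:exc}, we have $K(R)\simeq K(\F_p)\oplus K(I)$ and $K(R')\simeq K(\Z)\oplus K(I)$. The same holds after adjoining polynomial variables. Since $I\in\sR$, the domain $R$ is $K$-regular.
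\end{proof}

\begin{remk}\label{rem:summand}
The summand coming from the base cannot simply be omitted. A non-zero ring $R$ maps to an algebraically closed field $L$. At a prime invertible in $L$, the $K(1)$-localization of $K(L)$ is non-zero. Since $K(R)\to K(L)$ is a map of ring spectra, the same is true for $K(R)$. Spectra that are bounded above are $K(1)$-acyclic, so $K_n(R)\ne0$ for infinitely many $n>0$.
\end{remk}

\section{Prescribing the Nil groups}\label{sec:Nil}

From now on $k=\Q$. We deduce Theorem~\ref{thm:Nil} and Corollary~\ref{cor:Bass} from the following result, whose proof occupies \S\S\ref{sec:seed}--\ref{sec:isolate}.

\begin{thm}\label{thm:single}
Let $W$ be a $\Q$-vector space of countably infinite dimension. For every $m\in\Z$, there is a reduced Tor-unital $\Q$-algebra $J_m$ such that
\[
NK_n(J_m\otimes P)\simeq W\otimes\Omega^{n-m}_P
\]
for all $n\in\Z$ and all smooth $\Q$-rings $P$.
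\end{thm}

\subsection{A thickened point}\label{sec:seed}

We need a non-reduced $\Q$-ring with trivial cotangent complex. The existence of such a ring was a question of Bhatt, and it is proven in \cite{QB}. To keep the paper self-contained, we give a short construction in the form we use. The count of rows against columns below is modeled on Greechie's orthomodular lattices without states \cite{Gr}. The Claim in the proof is the algebraicity condition from the theory of test spaces \cite{FGR}.

\begin{prop}\label{prop:seed}
There is a countable $\Q$-ring $A=\Q\oplus\fm$, where $\fm$ is a non-zero nil ideal, such that $\LL_{A/\Q}=0$.
\end{prop}

\begin{proof}
Consider pairs $(M,e)$, where $M$ is a countable commutative monoid and $0\ne e\in M$, such that
\begin{enumerate}
\item[(a)] $x+z=y+z=e$ implies $x=y$;
\item[(b)] for some $l$, the element $e$ is not a sum of more than $l$ non-zero elements.
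\end{enumerate}
An example is $(\mathbb{N},1)$. By (b), $x+y=0$ implies $x=y=0$. Write $x\le e$ if $e\in x+M$. Let $A(M,e)$ be the quotient of $\Q[M]$ by the span of the $[x]$ with $x\not\le e$. The elements $[x]$ with $0\ne x\le e$ form a basis of a nilpotent ideal of $A(M,e)$ with quotient $\Q$.

We construct another such pair $(M',e')$, and a homomorphism $\iota$ from $B=A(M,e)$ to $B'=A(M',e')$, such that $\iota[e]=[e']$ and $\iota_*:H_*(\LL_{B/\Q})\to H_*(\LL_{B'/\Q})$ is zero. Iterating and passing to the colimit then proves the proposition.

\textbf{Step 1.} Fix $a>3l$ and $b=a+1$. Let $N$ be the additive monoid of $a\times b$ matrices over $M$. Let $\mathcal T\subset N$ consist of the matrices $(r_i+c_j)_{i,j}$ with $\sum_ir_i+\sum_jc_j=e$.

\noindent\textbf{Claim:} \emph{If $x+z$, $y+z$ and $x+w$ lie in $\mathcal T$, then so does $y+w$.}

Choose data $(r_i),(c_j)$ for each of the three given matrices. By (b), there are indices $i_0,j_0$ such that $r_{i_0}=c_{j_0}=0$ for all three. Define homomorphisms $N\to M$ by
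\[
\sigma(v)=\sum_iv_{ij_0}+\sum_jv_{i_0j},\qquad
\sigma_{ij}(v)=v_{ij}+\sum_{i'\ne i}v_{i'j_0}+\sum_{j'\ne j}v_{i_0j'} .
\]
Each of them sends the three matrices to $e$. By (a), each takes the same value on $x$ and $y$, and hence sends $v=y+w$ to $e$. Comparing $\sigma(v)=e$ with $\sigma_{ij}(v)=e$ and using (a) again, we get $v_{ij}=v_{ij_0}+v_{i_0j}$. So $v\in\mathcal T$, which proves the Claim.

Write $x\sim y$ if $x+w\in\mathcal T\Leftrightarrow y+w\in\mathcal T$ for all $w\in N$. This is a congruence, and we let $M'=N/{\sim}$. By the Claim,
\begin{equation}\label{eq:persp}
x+z\in\mathcal T\ \text{ and }\ y+z\in\mathcal T\quad\Rightarrow\quad x\sim y .
\end{equation}
So $\mathcal T$ is exactly one class $e'$, and (a) holds for $(M',e')$. We have $e'\ne0$ since $0\notin\mathcal T$. Every entry of a matrix in $\mathcal T$ is $\le e$. This gives (b) with the bound $abl$. It also shows that placing an element of $M$ in position $(i,j)$ defines a ring homomorphism $\phi_{ij}:B\to B'$.

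For ring homomorphisms $\phi,\psi:B\to B'$, define their convolution by $(\phi*\psi)[x]=\phi[x]\,\psi[x]$. Let $x+x'=e$. A matrix with one row, or one column, constantly equal to $x$ and zeros elsewhere is completed to an element of $\mathcal T$ by adding $x'$ along the first row. By \eqref{eq:persp}, the convolution of the $\phi_{ij}$ along any row or any column is therefore one and the same homomorphism $\iota$, and $\iota[e]=[e']$. Moving the $(i,j)$ entry into the completing matrix, we find in the same way that
\[
\psi_{ij}:=\mathop{\ast}_{j'\ne j}\phi_{ij'}=\mathop{\ast}_{i'\ne i}\phi_{i'j}.
\]

\textbf{Step 2.} Let $H=H_*(\LL_{B/\Q})$, and let $\Delta_q:B\to B^{\otimes q}$ be given by $[x]\mapsto[x]^{\otimes q}$. The homology of $\LL_{B^{\otimes q}/\Q}$ is a sum of $q$ copies of $H\otimes B^{\otimes(q-1)}$, one for each factor. Let $\delta:H\to H\otimes B$ be the first component of $\Delta_{2*}$. Since $\Delta_q=(1\otimes\Delta_{q-1})\Delta_2$ is symmetric, each component of $\Delta_{q*}$ is $(1\otimes\Delta_{q-1})\delta$.

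Let $D(\phi,\psi)$ be $\delta$ followed by $\xi\otimes y\mapsto\psi(y)\,\phi_*(\xi)$. The above gives the Leibniz rule
\[
(\phi_1*\cdots*\phi_q)_*=\sum\nolimits_jD\bigl(\phi_j,\mathop{\ast}_{j'\ne j}\phi_{j'}\bigr).
\]
Thus every row and every column of the $a\times b$ array $D(\phi_{ij},\psi_{ij})$ has sum $\iota_*$. Hence $a\iota_*=b\iota_*$, and $\iota_*=0$.
\end{proof}

We fix such a ring $A$, and identify $W$ with $\fm\otimes t\Q[t]$.

\begin{lem}\label{lem:NKA}
For $n\in\Z$, there are isomorphisms $NK_n(A\otimes P)\simeq W\otimes\Omega_P^{n-1}$, natural in $P$.
\end{lem}

\begin{proof}
We have $NK(P)=0$, and $A$ is a filtered union of rings with nilpotent augmentation ideals. So Goodwillie's theorem \cite{Go} identifies $NK_n(A\otimes P)$ with the relative group $NHC_{n-1}(A\otimes P,\fm\otimes P)$. By the natural isomorphism $NHC_*\simeq HH_*\otimes t\Q[t]$ of \cite[(1.2)]{CHWW1}, this is $HH_{n-1}(A\otimes P,\fm\otimes P)\otimes t\Q[t]$.

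Since $\LL_{A/A\otimes A}\simeq\LL_{A/\Q}[1]=0$, Lemma~\ref{lem:TU}(3) gives $HH_i(A)=0$ for $i>0$. The K\"unneth formula and the Hochschild--Kostant--Rosenberg theorem then give $HH_*(A\otimes P,\fm\otimes P)=\fm\otimes\Omega_P^*$.
\end{proof}

\subsection{An admissible algebra with non-zero Nil groups}

\begin{lem}\label{lem:cone}
There is a surjection $S\to A$ with Tor-unital kernel, where $S$ is a sequential colimit of polynomial rings over $\Q$.
\end{lem}

\begin{proof}
Write $A=S_0/\fa$ with $S_0$ a polynomial ring. As $\Omega^1_A=0$, the map $d:\fa\to\Omega^1_{S_0}\otimes_{S_0}A$ is surjective. For each variable $x$, choose $a_x\in\fa$ with image $dx$. The endomorphism $x\mapsto x-a_x$ of $S_0$ is compatible with $S_0\to A$, and it induces zero on $\Omega^1_{S_0}\otimes_{S_0}A$. Let $S$ be the colimit of its iterates. Then $\LL_{S/\Q}\Lot_SA=0$. Together with $\LL_{A/\Q}=0$, this gives $\LL_{A/S}=0$, and Lemma~\ref{lem:TU}(3) applies.
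\end{proof}

We now use \S\ref{sec:loop} with
\[
\fc=\ker(S\to A),\qquad C=\Q\oplus\fc\subset S,\qquad E=NK .
\]

\begin{prop}\label{prop:c}
The $C$-algebra $\fc$ is admissible, and $NK_n(\fc\otimes P)\simeq W\otimes\Omega^n_P$ naturally in $P$.
\end{prop}

\begin{proof}
The ring $S$ is a domain, so $\fc$ is reduced. By Lemma~\ref{lem:intrinsic}, $\fc$ is Tor-unital in $C$, which is condition (2) of Definition~\ref{defn:adm}.

Since $\fc A=0$ and $\sI/\fc\sI=\Q$, we have $A\br r=A$. So we have extensions
\[
0\to\fc\br r\otimes P\to S\br r\otimes P\to A\otimes P\to0,
\]
compatibly in $r$. The middle term is a filtered colimit of polynomial rings over $P$, so its Nil groups vanish. By excision, the boundary maps $NK_{n+1}(A\otimes P)\to NK_n(\fc\br r\otimes P)$ are isomorphisms. This proves condition (3), and the formula follows from Lemma~\ref{lem:NKA}.
\end{proof}

\subsection{Isolating one degree}\label{sec:isolate}

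\begin{proof}[Proof of Theorem~\ref{thm:single}]
Let $N\ge1$ and $T=\Q[u_1^{\pm1},\cdots,u_N^{\pm1}]$. The space $\Omega^*_T$ has the basis $u^a\omega_H$, where $a\in\Z^N$, $H\subset\{1,\cdots,N\}$ and $\omega_H=\bigwedge_{i\in H}du_i/u_i$. Let $\omega=\omega_{\{1,\cdots,N\}}$ and $|a|=\max_i|a_i|$. For $s\ge 0$, let $\Omega_{\le s}$ be the span of the basis elements with $|a|\le s$.

Choose distinct primes $p_1,\cdots,p_N$. Let $\sigma$ be the automorphism of $T$ with $\sigma(u_i)=p_iu_i$. It multiplies $u^a\omega_H$ by $p^a=\prod_ip_i^{a_i}$, which equals $1$ only for $a=0$. Let $\tau_i$ be the automorphism that inverts $u_i$ and fixes the other variables. For $r\ge1$, choose a polynomial $g_r$ with integer coefficients such that $g_r(1)\ne0$ and $g_r(p^a)=0$ whenever $0<|a|\le r$. Put
\[
\theta_r=(1-\tau_1)\cdots(1-\tau_N)\,g_r(\sigma)\in\Z[\operatorname{Aut}(T)].
\]
Then $\theta_r$ preserves every $\Omega_{\le s}$, maps $\Omega_{\le r}$ into $\Q\omega$, and multiplies $\omega$ by $2^Ng_r(1)\ne0$. Consequently,
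\begin{equation}\label{eq:telescope}
\varinjlim\bigl(\Omega^*_T\xrightarrow{\theta_1}\Omega^*_T\xrightarrow{\theta_2}\cdots\bigr)\simeq\Q,\quad\text{placed in degree } N.
\end{equation}

The $C$-algebra $J=\fc\otimes T$ is admissible, and $\operatorname{Aut}(T)$ acts on it. By Proposition~\ref{prop:c}, we have equivariant isomorphisms
\[
NK_n(J\otimes P)\simeq W\otimes\bigoplus\nolimits_{i+j=n}\Omega^i_T\otimes\Omega^j_P .
\]
Write each $\theta_r$ as a finite sum of automorphisms with signs. Starting with a point $Y_1$, we apply Theorem~\ref{thm:loop}(3) repeatedly and precompose with the diagonal. This gives algebra homomorphisms
\[
\Lambda_{Y_1}J\xrightarrow{h_1}\Lambda_{Y_2}J\xrightarrow{h_2}\Lambda_{Y_3}J\to\cdots
\]
such that $h_r\otimes P$ induces $\theta_r$ on $NK_{*+1}(J\otimes P)$ for every $P$. Let $J_{N-1}$ be the colimit. It is admissible, and \eqref{eq:telescope} gives
\[
NK_n(J_{N-1}\otimes P)\simeq W\otimes\Omega_P^{\,n+1-N}.
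\]
This proves the theorem for $m\ge0$. For $m<0$, we define $J_m=\Lambda J_{m+1}$ by descending induction and use Lemma~\ref{lem:loop}.
\end{proof}

\subsection{Applications}

\begin{proof}[Proof of Theorem~\ref{thm:Nil}]
The implication $(1)\Rightarrow(2)$ follows from \eqref{eq:typical}. Conversely, under (2) we can write $V_m\simeq W^{(X_m)}$ for some sets $X_m$, possibly empty. Put
\[
R=\Bigl(\bigoplus\nolimits_{m\in\Z}\bigoplus\nolimits_{X_m}J_m\Bigr)^+ .
\]
This is a reduced $\Q$-ring. By excision and Theorem~\ref{thm:single} with $P=\Q$, we have $NK_n(R)\simeq V_n$ for all $n$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Bass}]
Let $R=J_{n-s}^+$. By excision and Theorem~\ref{thm:single}, the cokernel of the split injection $K_n(R[t_1,\cdots,t_j])\to K_n(R[t_1,\cdots,t_{j+1}])$ is
\[
NK_n(R[t_1,\cdots,t_j])\simeq W\otimes\Omega^s_{\Q[t_1,\cdots,t_j]}.
\]
This vanishes for $j<s$, and it is non-zero for $j=s$.
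\end{proof}

\begin{thebibliography}{99}

\bibitem{Ba} H. Bass, \emph{Some problems in ``classical'' algebraic $K$-theory}, in Algebraic $K$-theory II, Lecture Notes in Math. \textbf{342}, Springer, 1973, 3--73.

\bibitem{BM} A. J. Berrick and M. Matthey, \emph{Homological realization of prescribed abelian groups via $K$-theory}, arXiv:math/0412365.

\bibitem{Cl} L. Claborn, \emph{Every abelian group is a class group}, Pacific J. Math. \textbf{18} (1966), 219--222.

\bibitem{CHWW1} G. Corti\~nas, C. Haesemeyer, M. E. Walker and C. Weibel, \emph{Bass' $NK$ groups and $cdh$-fibrant Hochschild homology}, Invent. Math. \textbf{181} (2010), 421--448.

\bibitem{CHWW2} G. Corti\~nas, C. Haesemeyer, M. E. Walker and C. Weibel, \emph{A negative answer to a question of Bass}, Proc. Amer. Math. Soc. \textbf{139} (2011), 1187--1200.

\bibitem{CT} G. Corti\~nas and A. Thom, \emph{Bivariant algebraic $K$-theory}, J. Reine Angew. Math. \textbf{610} (2007), 71--123.

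\bibitem{FGR} D. J. Foulis, R. J. Greechie and G. T. R\"uttimann, \emph{Logicoalgebraic structures II. Supports in test spaces}, Internat. J. Theoret. Phys. \textbf{32} (1993), 1675--1690.

\bibitem{Ge} S. M. Gersten, \emph{On the spectrum of algebraic $K$-theory}, Bull. Amer. Math. Soc. \textbf{78} (1972), 216--219.

\bibitem{Go} T. G. Goodwillie, \emph{Relative algebraic $K$-theory and cyclic homology}, Ann. of Math. \textbf{124} (1986), 347--402.

\bibitem{Gr} R. J. Greechie, \emph{Orthomodular lattices admitting no states}, J. Combin. Theory Ser. A \textbf{10} (1971), 119--132.

\bibitem{KV} M. Karoubi and O. Villamayor, \emph{$K$-th\'eorie alg\'ebrique et $K$-th\'eorie topologique I}, Math. Scand. \textbf{28} (1971), 265--307.

\bibitem{Mo} M. Morrow, \emph{Pro unitality and pro excision in algebraic $K$-theory and cyclic homology}, J. Reine Angew. Math. \textbf{736} (2018), 95--139.

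\bibitem{QB} \emph{On a question of Bhatt}, preprint (2026), arXiv:2612.37867.

\bibitem{Q1} D. Quillen, \emph{On the (co-)homology of commutative rings}, Proc. Sympos. Pure Math. \textbf{17}, Amer. Math. Soc., 1970, 65--87.

\bibitem{Q2} D. Quillen, \emph{On the cohomology and $K$-theory of the general linear groups over a finite field}, Ann. of Math. \textbf{96} (1972), 552--586.

\bibitem{Q3} D. Quillen, \emph{Module theory over nonunital rings}, notes, 1996.

\bibitem{RSW} M. Ramzi, V. Sosnilo and C. Winges, \emph{Every spectrum is the $K$-theory of a stable category}, preprint (2024).

\bibitem{Su} A. A. Suslin, \emph{Excision in integer algebraic $K$-theory}, Trudy Mat. Inst. Steklov. \textbf{208} (1995), 290--317.

\bibitem{Ta} G. Tamme, \emph{Excision in algebraic $K$-theory revisited}, Compos. Math. \textbf{154} (2018), 1801--1814.

\bibitem{Wa} J. B. Wagoner, \emph{Delooping classifying spaces in algebraic $K$-theory}, Topology \textbf{11} (1972), 349--370.

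\bibitem{We1} C. Weibel, \emph{Mayer--Vietoris sequences and module structures on $NK_*$}, Lecture Notes in Math. \textbf{854}, Springer, 1981, 466--493.

\bibitem{We2} C. Weibel, \emph{The $K$-book}, Grad. Stud. Math. \textbf{145}, Amer. Math. Soc., 2013.

\end{thebibliography}

\end{document}
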